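\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\RP}{\mathbb R\mathrm P}
\newcommand{\MR}{\mathrm{MR}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathbf X}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Map}{\operatorname{Map}}

\title{\bf Algebraic approximation of submanifolds and spaces of real polynomial systems}
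\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact smooth submanifold of $\R^n$, $S^n$ or $\RP^n$. We prove that an arbitrarily small isotopy carries $M$ onto a nonsingular real algebraic subset of the same ambient space. This removes the restriction $2\dim M<n$ from the Nash--Tognoli theorem, and the extra dimension from a theorem of Akbulut and King. More generally, we show that a submanifold of any compact nonsingular real algebraic set can be approximated in this way if and only if its class in Real cobordism is algebraic. The proof rests on a scanning argument for spaces of overdetermined systems of real polynomials.
\end{abstract}

\section{Introduction}

\paragraph{Algebraic approximation and the motivation.}
Can every compact smooth submanifold $M\subset\R^n$ be approximated by nonsingular real algebraic subsets of $\R^n$? The question goes back to the work of Nash \cite{Na}. The classical results are the following.

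\begin{theorem}[\cite{Na}, \cite{To}, \cite{AK1}]\label{thm: classical}
Let $M\subset\R^n$ be a compact smooth submanifold.
\begin{enumerate}
\item[\rm(i)] If $2\dim M<n$, then $M$ can be approximated by nonsingular algebraic subsets of $\R^n$.
\item[\rm(ii)] In all dimensions, $M$ can be approximated by the nonsingular loci of algebraic subsets of $\R^n$, and by nonsingular algebraic subsets of $\R^{n+1}$.\qed
\end{enumerate}
\end{theorem}

As far as we know, the question has remained open since Akbulut and King proved (ii). The difficulty is easy to describe. If $M$ is approximated by the image of the real part of a smooth variety, two conjugate non-real points of that variety may have the same real image. This produces unwanted singular points, and general position removes them only when $2\dim M<n$.

Our approach comes from the work of Kozlowski and Yamaguchi \cite{KY} on spaces of real resultants. Following Segal \cite{Se}, they regard a system of real polynomials as a conjugation invariant configuration of roots, stabilize, and identify the limit with a loop space by scanning. We apply this idea to systems of $N+c$ equations in $N$ variables, where $c$ is the codimension of $M$. The systems which have a root form a resultant locus of codimension $c$. This locus is nonsingular at the systems with a single simple root, and the unwanted points above correspond to systems with a pair of conjugate roots. Scanning identifies the space of all systems with an equivariant loop space of a Thom space. The removal of the unwanted points thus becomes a problem in cobordism, which can be solved.

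\paragraph{Definitions and notation.}
Real algebraic sets and regular maps are understood as in \cite{BCR}. A {\it variety} is a reduced quasi-projective scheme over $\R$. Manifolds, smooth varieties and nonsingular algebraic sets have pure dimension, and submanifolds have no boundary.

Let $G=\Z/2$, let $\sigma$ be its sign representation, and let $\rho=1+\sigma$, which is $\C$ with complex conjugation. In a topological context a variety $T$ stands for the $G$-space $T(\C)$, while a real algebraic set carries the trivial action. Let $\MR$ be Landweber's Real cobordism spectrum, formed by the Thom spaces $\MU(r)$ with complex conjugation. We write
$$h^j(T)=\MR^{j\rho}(T),\qquad \LL_j=\MU_{2j},\qquad \LL=\textstyle\bigoplus_j\LL_j .$$

\begin{definition}
Let $X$ be a nonsingular real algebraic set of dimension $n$, and let $M\subset X$ be a compact smooth submanifold of codimension $c\geq1$.

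(i) We say that $M$ {\it admits an algebraic approximation} in $X$ if every $C^\infty$ neighborhood of the inclusion $M\to X$ contains an embedding whose image is a nonsingular algebraic subset of $X$.

(ii) Let $\nu$ be the normal bundle of $M$. We denote by $[M]\in h^c(X)$ the pull-back of the Thom class under the collapse map $X\to\Th(\nu)\subset\Th(\nu\otimes\C)$.

(iii) Suppose that $X$ is compact. A {\it complexification} of $X$ is a smooth variety $\XX$ with $\XX(\R)=X$. Any two agree on Zariski neighborhoods of $X$, and these can be taken affine. For a projective morphism $f:W\to\XX$ from a smooth variety of dimension $n-j$, put $[W]=f_*(1)|_X\in h^j(X)$. Integral linear combinations of such classes are called {\it algebraic}.\qed
\end{definition}

\paragraph{Related known results.}
The analogue of Theorem \ref{thm: classical}(i) for $\RP^n$ is due to King \cite{Ki}. For a general ambient set, the closest result is that of Benoist.

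\begin{theorem}[{\cite[Theorems 0.6 and 0.7]{Be}}]\label{thm: Benoist}
Let $X$ be a compact nonsingular real algebraic set and $M\subset X$ a compact submanifold. Suppose that the inclusion of $M$ is bordant to a regular map from a compact nonsingular real algebraic set. If $2\dim M<\dim X$, then $M$ admits an algebraic approximation. The inequality cannot be dropped.\qed
\end{theorem}

Banecki \cite{B3} recently found a null-bordant submanifold which is not even approximable by nonsingular loci. In the same paper he proposed Real-oriented cohomology theories, $\MR$ among them, as a source of obstructions. We shall use another theorem of his, which builds on the work of Bochnak and Kucharz \cite{BK}.

\begin{theorem}[\cite{B1}, \cite{B2}]\label{thm: Banecki}
Let $H$ be a smooth variety which is rational over $\R$, and $X$ a compact nonsingular real algebraic set. Then every smooth map $X\to H(\R)$ which is homotopic to a regular map is a $C^\infty$ limit of regular maps.\qed
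\end{theorem}

Indeed, $H(\R)$ is uniformly retract rational by the main theorem of \cite{B2}, so \cite[Theorem 1.5]{B1} applies.

\paragraph{The main results.}
We show that Real cobordism gives the only obstruction, in all dimensions.

\begin{theorem}\label{thm: I}
Let $X$ be a compact nonsingular real algebraic set, and $M\subset X$ a compact smooth submanifold of codimension $c\geq1$. Then $M$ admits an algebraic approximation in $X$ if and only if the class $[M]\in h^c(X)$ is algebraic.
\end{theorem}

The obstruction vanishes for spheres and projective spaces, and this answers the question above.

\begin{theorem}\label{thm: II}
Let $X$ be $\R^n$, $S^n$ or $\RP^n$. Then every compact smooth submanifold of $X$ of positive codimension admits an algebraic approximation in $X$.
\end{theorem}

\begin{remark}
(i) If $2\dim M<\dim X$, passage to fixed points identifies $h^c(X)$ with the unoriented cobordism group $\mathrm{MO}^c(X)$. This accounts for the range in Theorem \ref{thm: Benoist}.

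(ii) In Theorem \ref{thm: II} one cannot also require the Zariski closure in $\PP^n$ to be smooth at its non-real points \cite{AK2}.\qed
\end{remark}

In \S\ref{sec: finite} we represent algebraic classes by finite morphisms. In \S\ref{sec: scanning} we prove the scanning theorem. In \S\ref{sec: polynomial} we construct a smooth rational variety which parametrizes polynomial systems, and in \S\ref{sec: spheres} we compute the algebraic classes of $S^n$ and $\RP^n$. These results are combined in \S\ref{sec: proofs}.

\section{Real cobordism and finite morphisms}\label{sec: finite}

Let $a\in\MR_{-\sigma}$ be the class of the inclusion $S^0\subset S^\sigma$, and let $\res:\MR_{s+j\rho}\to\MU_{s+2j}$ be the forgetful map. The cofibration $G_+\to S^0\to S^\sigma$ shows that the kernel of $\res$ consists of the multiples of $a$. Let $v_i\in\LL_{2^i-1}\otimes\Z_{(2)}$ be the usual Brown--Peterson generators, with $v_0=2$.

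\begin{theorem}[\cite{HK}; see also {\cite[Appendix]{GM}}]\label{thm: HK}
{\rm(i)} For all $j\in\Z$, the map $\res:\MR_{j\rho}\to\LL_j$ is an isomorphism and $\MR_{j\rho-1}=0$.

{\rm(ii)} After localization at $2$, the coefficient ring of $\MR$ is generated over $\LL=\MR_{*\rho}$ by $a$ and by classes $v_{i,l}$ $(i\geq0,\ l\in\Z)$. The degree of $v_{i,l}$ lies in $2^{i+2}l+\Z\rho$, and $\res v_{i,l}=\pm v_i$.\qed
\end{theorem}

Real vector bundles have Thom classes in $\MR$. Hence $h^*$ has Chern classes, Gysin sequences, and push-forwards along projective morphisms of smooth varieties, with the projection formula and transversal base change (\cite{Ar}, \cite{HK}). By (i), $h^*$ agrees with $\MU^{2*}$ on products of Grassmannians, so the universal formulas of complex cobordism hold in $h^*$. The group $\LL$ is generated by products of projective spaces and Milnor hypersurfaces, and these are defined over $\R$.

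For a smooth projective variety $P$, let $\Ch(P)\subset h^*(P)$ be the subring generated by $\LL$ and the Chern classes of algebraic vector bundles. Let $\pi:\PP(E)\to P$ be the bundle of lines in a vector bundle of rank $k$, and put $\zeta=c_1(\OO(1))$. By Quillen's formula \cite{Qu}, $u_E=\pi_*(\zeta^{k-1})$ is a polynomial in the Chern classes of $E$ with constant term $1$. Chern classes are nilpotent, so $u_E$ has an inverse of the same form, and
\begin{equation}\label{eq: unit}
\eta=\pi_*\big(\zeta^{k-1}\,\pi^*(u_E^{-1}\eta)\big)\qquad\mbox{for }\eta\in h^*(P).
\end{equation}

The first half of the next proof gives a version of the flat push-forward theorem of Koll\'ar and Voisin \cite{KV}, which Huang \cite{Hu} extended to algebraic cobordism. The device of blowing up a graph is taken from \cite{KV}.

\begin{lemma}\label{lmm: moving}
Let $f:P\to T$ be a morphism of smooth projective varieties with $n=\dim T\geq1$. Put $e=\dim P-n$, and let $\eta\in\Ch(P)$ have degree $e+c$, where $c\geq1$. Then $f_*\eta=f_{+*}(1)-f_{-*}(1)$ for some finite morphisms $f_\pm:W_\pm\to T$ from smooth, possibly empty, varieties of dimension $n-c$.
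\end{lemma}

\begin{proof}
We first modify $(P,f,\eta)$ without changing $f_*\eta$. Put $\delta=\max_x\dim f^{-1}(x)-e$, and suppose that $\delta>0$. Let $P'$ be the blow-up of $T\times P$ along the graph of $f$, with projections $f':P'\to T$ and $q:P'\to P$. The exceptional divisor is $D=\PP(E)$, where $E$ is the pull-back of the tangent bundle of $T$. Put
$$\eta'=c_1(\OO(D))\,c_1(\OO(-D))^{n-1}\,q^*(u_E^{-1}\eta)\in\Ch(P').$$
Since $f'=fq$ on $D$, (\ref{eq: unit}) gives $f'_*\eta'=f_*\eta$. The fiber of $f'$ over $x$ is the union of an open subset of $P$ and a $\PP^{n-1}$-bundle over $f^{-1}(x)$. Its dimension is at most $e+n+\delta-1$, while $\dim P'-n=e+n$. Thus $\delta$ has decreased. By repeating this step we may assume that all fibers of $f$ have dimension at most $e$.

This property persists when $P$ is replaced by a projective bundle over $P$, or by its product with a smooth projective variety. By (\ref{eq: unit}), the first operation lets us replace vector bundles by line bundles. The second absorbs the coefficients from $\LL$. By linearity we may therefore assume that $\eta=c_1(L_1)\cdots c_1(L_{e+c})$ for line bundles $L_i$.

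Let $A$ be a very ample line bundle on $P$, and put $\theta(k)=f_*\prod_ic_1(L_i\otimes A^k)$. By the formal group law, $\theta(k)$ is a finite linear combination of fixed classes whose coefficients in $\LL\subset\LL\otimes\Q$ are polynomials in $k$. So some iterated difference of $\theta$ vanishes, and $\theta(0)$ is an integral combination of values $\theta(k)$ with $k$ as large as we please. Hence we may assume that each $L_i$ is very ample, and that any $n+1$ distinct points impose independent conditions on its sections.

The sections of $L_i$ which vanish on a given subvariety of positive dimension then have codimension at least $n+1$. As $\dim T=n$, a general section of $L_1$ vanishes on no positive dimensional component of any fiber of $f$. We repeat this argument on its zero locus with $L_2$, and so on. Together with Bertini's theorem, this shows that general real sections of $L_1,\dots,L_{e+c}$ cut out transversally a smooth variety which is finite over $T$. Its class is $f_*\eta$.
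\end{proof}

\begin{theorem}\label{thm: finite}
Let $X$ be a compact nonsingular real algebraic set of dimension $n\geq c\geq1$. Every algebraic class in $h^c(X)$ has the form $[W]$, where $W$ is a smooth variety which is finite over an affine complexification of $X$.
\end{theorem}

\begin{proof}
The classes of this form constitute a submonoid $\mathcal E\subset h^c(X)$. Applying Lemma \ref{lmm: moving} with $\eta=1$ to smooth compactifications, we see that $\mathcal E$ generates the group of algebraic classes. It remains to show that $\mathcal E$ is a group. For this it suffices to find, for every algebraic $x$, an integer $m>0$ with $-mx\in\mathcal E$.

Consider the Chern--Dold character
$$\chi:h^c(X)\to\MU^{2c}(X)\to\bigoplus_{j\geq c}H^{2j}(X;\Q)\otimes\LL_{j-c}.$$
Its kernel is torsion, since restriction followed by transfer is multiplication by $2$. If $x$ is algebraic, the Riemann--Roch formula shows that the $j$-th component $\chi_j(x)$ is a sum of terms $z\otimes v$, where $z$ is the restriction to $X$ of a rational algebraic cycle of codimension $j$ on an affine complexification $\XX$. Say that $x$ has {\it order} $\geq j$ if $\chi_i(x)=0$ for all $i<j$.

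We claim that for each such term there is $y\in\mathcal E$ of order $\geq j$ such that $\chi_j(y)$ is a positive multiple of $z\otimes v$. The Chern character identifies $K_0(\XX)\otimes\Q$ with the rational Chow ring. As $\XX$ is affine, there are therefore vector bundles $E_\pm$ of some rank $k$ with $\operatorname{ch}E_\pm=k\pm bz$, where $b>0$. They are the pull-backs of the universal quotient bundle $U$ under morphisms $g_\pm:\XX\to T$ to a large Grassmannian. Let $\eta\in h^c(T)$ be $v$ times the $j$-th Newton polynomial in the Chern classes of $U$. Write $\eta=\eta_+-\eta_-$, where $\eta_\pm=f_{\pm*}(1)$ are given by Lemma \ref{lmm: moving} with $P=T$. After a general real translation, $g_\pm$ is transversal to $f_\pm$. Thus
$$y=(g_+^*\eta_++g_-^*\eta_-)|_X\in\mathcal E.$$
On rational cohomology, $g_\pm^*$ vanish in positive degrees below $2j$, and $g_-^*=-g_+^*$ in degree $2j$. Hence $y$ has order $\geq j$, and $\chi_j(y)=\chi_j(g_+^*\eta|_X)=j!\,b\,z\otimes v$. This proves the claim.

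We now use descending induction on the order. If $x$ has order $\geq j$ with $2j>n$, then $x$ is torsion and there is nothing to prove. For an algebraic $x$ of order $\geq j$, the claim, applied to the terms of $-\chi_j(x)$, gives $m>0$ and $y\in\mathcal E$ such that $mx+y$ has order $\geq j+1$. By induction $-m'(mx+y)\in\mathcal E$ for some $m'>0$. Adding $m'y$, we get $-m'mx\in\mathcal E$.
\end{proof}

\section{Spaces of systems and scanning maps}\label{sec: scanning}

In this section we prove the scanning theorem (Theorem \ref{thm: scanning}). Our systems are analytic versions of Voevodsky's framed correspondences, and the theorem is a topological relative of the description of algebraic cobordism in \cite{EHKSY}. The proof scans one real direction at a time, as in \cite{Se} and \cite{KY}, and uses walls as in \cite{GRW}.

By a {\it presheaf} we mean a presheaf of sets on the category of compact polyhedra and continuous maps. A property of sections holds {\it locally} if it holds on a polyhedral neighborhood of each point. Homotopical terms apply to a presheaf $F$ through the simplicial set $F(\Delta^\bullet)$, and {\it equivalence} means weak homotopy equivalence.

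\begin{lemma}\label{lmm: local}
{\rm(i)} Let $F\to F'$ be a map of presheaves. Suppose that every section of $F'$ is locally in the image, and that sections of $F$ with the same image are locally equal. Then the map is an equivalence.

{\rm(ii)} If every section of $F$ lies locally in one of the subpresheaves $F_\alpha$, then $F$ is the homotopy colimit of the finite intersections of the $F_\alpha$.
\end{lemma}

\begin{proof}
Suppose first that $F\subset F'$. Take a map from a pair $(K,K_0)$ of finite ordered simplicial complexes to $(F'(\Delta^\bullet),F(\Delta^\bullet))$. Restriction to the simplices of a fine barycentric subdivision $K'$ of $K$ gives a map $K'\to F(\Delta^\bullet)$. The straight line homotopy to the last vertex map $K'\to K$ joins it to the original map, as a map of pairs. So the inclusion is an equivalence.

In general, let $F''$ be the image of $F$. The case just treated applies to $F''\subset F'$ and to the diagonals $F\subset F\times_{F''}\cdots\times_{F''}F$. Since $F''$ is the realization of the \v Cech nerve of $F\to F''$, we obtain (i). For (ii), apply (i) to $\bigcup F_\alpha\subset F$.
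\end{proof}

Let $V=\C^N$, and let $\xi$ be an algebraic vector bundle of rank $r>N$ on a smooth variety $B$. We identify $B$ with the zero section. The {\it zeros} of a map to $\xi$ are the points sent to $B$.

\begin{definition}\label{def: system}
Let $C\subset V$ be locally closed, and let $S$ be a compact polyhedron.

(i) A {\it system on $C$ with parameters in $S$} consists of a compact set $Z\subset S\times C$ and a germ $\phi$ along $Z$ of a continuous map $S\times V\to\xi$ which is holomorphic in the second variable. We require that $Z=\phi^{-1}(B)\cap(S\times C)$ for some representative of $\phi$, and that $t$ is an isolated zero of $\phi(s,\cdot)$ for each $(s,t)\in Z$. Systems form a presheaf $F(C)$, based at the empty system.

(ii) We define $F^{\rm top}(C)$ in the same way from germs of continuous maps $S\times C\to\xi$, without asking that the zeros be isolated.

(iii) If $C$ is $G$-invariant, equivariant germs along invariant sets $Z$ define the presheaves $F_\R(C)$ and $F_\R^{\rm top}(C)$ of {\it real} systems. Here $G$ acts trivially on $S$.\qed
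\end{definition}

Systems can be restricted to closed subsets of $C$, and an open subset $C'\subset C$ gives an inclusion $F(C')\subset F(C)$. Topological sums of sets $C$ give products of presheaves.

Let $C_+$ be the one-point compactification of $C$. Taking the germ of a map along its zeros defines
$$\Map^*(C_+,\Th\xi)\to F^{\rm top}(C).$$
This is a trivial Kan fibration, and so is its equivariant version. Indeed, give $\Th\xi\setminus B$ the topology of the metric open cone on the sphere bundle. It is then an equivariant absolute retract. So a map which is given near $Z$, on $\partial\Delta^k\times C_+$ and on $\Delta^k\times\{\infty\}$ extends over $\Delta^k\times C_+$ with no new zeros. We thus obtain the {\it scanning maps}
$$F(C)\to F^{\rm top}(C)\simeq\Map^*(C_+,\Th\xi),\qquad
F_\R(C)\to F_\R^{\rm top}(C)\simeq\Map^*(C_+,\Th\xi)^G.$$

\begin{lemma}\label{lmm: point}
Both scanning maps are equivalences for $C=\{0\}$.
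\end{lemma}

\begin{proof}
Let $J$ be the presheaf of continuous families of holomorphic germs $\phi:(V,0)\to\xi$ which have no zero, or an isolated zero, at $0$. Let $J^\circ\subset J$ be defined by $\phi(0)\notin B$. By Lemma \ref{lmm: local}(i),
$$J/J^\circ\simeq F(\{0\})\qquad\mbox{and}\qquad \xi/(\xi\setminus B)\simeq F^{\rm top}(\{0\}),$$
where the quotients are taken as presheaves. Evaluation $J^\circ\to\xi\setminus B$ is an equivalence, by the homotopy $\phi(\tau t)$. It remains to show that evaluation $J\to\xi$ is an equivalence. By Lemma \ref{lmm: local}(ii), we may replace $B$ by an open subset of a holomorphic chart on which $\xi$ is trivial. The germs of maps to this open set deform to constant germs. We are thus reduced to showing that $J$ is contractible when $\xi=\C^r$ and $B=\{0\}$.

Let $\mathfrak m$ be the maximal ideal of $\OO_{V,0}$. The condition $\dim\OO_{V,0}/((\phi)+\mathfrak m^{k+1})\leq k$ is open and implies $\mathfrak m^k\subset(\phi)$. Hence, given finitely many simplices of $J$, there is $k$ with $\mathfrak m^k\subset(\phi)$ for all the germs which occur. By Nakayama's lemma, terms of order greater than $k$ can be changed without changing the ideal $(\phi)$. Deform $\phi$ linearly to $j^k\phi+\omega$, where $j^k\phi$ is the Taylor polynomial and
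$$\omega=(t_1^{k+1},\dots,t_N^{k+1},0,\dots,0).$$
Then deform it to $\omega$ through the polynomial maps $\tau j^k\phi+\omega$, all of which have finitely many zeros. Thus $J$ is contractible.

In the real case we use invariant charts at the real points of $B$. All the deformations preserve real germs.
\end{proof}

Regard $V$ as $\R^N\oplus\sqrt{-1}\,\R^N$. Fix a real coordinate subspace $C\subset V$ and a coordinate axis not contained in it. The axis is either real or imaginary. For a subset $I$ of the axis, write $F\langle I\rangle=F(C\times I)$. We use $F_\R\langle I\rangle$ in the same way when the axis is real or $I=-I$.

\begin{lemma}\label{lmm: intervals}
The following hold for $F$, and for $F_\R$ whenever it is defined.
\begin{enumerate}
\item[\rm(i)] An inclusion of nonempty open intervals induces an equivalence.
\item[\rm(ii)] If $I$ is a compact interval, restriction to its midpoint is an equivalence.
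\item[\rm(iii)] If $I$ is a bounded half-open interval, $F\langle I\rangle$ is contractible.
\item[\rm(iv)] If $I$ is an open interval, $F\langle I\rangle$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Positive dilations of $V$ and translations along the axis are holomorphic. They preserve $C\times\R$ and induce all increasing affine maps of the axis. It follows that inclusions of bounded open intervals, and restrictions between nondegenerate compact intervals, are equivalences.

Since $Z$ is compact, an unbounded open interval gives the union of the presheaves of its bounded open subintervals. This proves (i). All zeros close to $Z$ are isolated in their fibers. So a system on $C\times\{b\}$ defines one on $C\times[b-\epsilon,b+\epsilon]$ for small $\epsilon$, and $F\langle\{b\}\rangle$ is the filtered colimit of the $F\langle[b-\epsilon,b+\epsilon]\rangle$. This proves (ii). For (iii), translate all zeros out through the closed end.

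A vertex of $F\langle I\rangle$ is a finite set of germs with isolated zeros. In a trivialization of $\xi$, the fiber component of each is a finite germ $(\C^N,0)\to(\C^r,0)$. As $r>N$, its image is a proper analytic germ, and so misses some arbitrarily small $w\in\R^r$. Subtracting $\tau w$, $0\leq\tau\leq1$, removes the zero, and the zeros stay in a small ball throughout. This can be done equivariantly, which proves (iv).
\end{proof}

\begin{lemma}\label{lmm: fibration}
{\rm(i)} The sequence $F\langle(-1,0)\rangle\to F\langle(-1,1]\rangle\to F\langle[0,1]\rangle$ is a homotopy fiber sequence. If the axis is real, the same holds for $F_\R$.

{\rm(ii)} If the axis is imaginary, $F_\R\langle(-1,1)\rangle\to F_\R\langle[-2,2]\rangle\to F\langle[1,2]\rangle$ is a homotopy fiber sequence.
\end{lemma}

\begin{proof}
(i) For a nonempty finite set $T\subset(0,1)$ with least element $b$, put
$$R_T=F\langle(b,1]\setminus T\rangle,\qquad E_T=F\langle(-1,b)\rangle\times R_T,\qquad D_T=F\langle[0,b)\rangle\times R_T.$$
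Then $E_T\subset F\langle(-1,1]\rangle$ and $D_T\subset F\langle[0,1]\rangle$ consist of the systems with no zero on the walls $C\times T$. Each fiber of $Z$ is finite, so every system locally avoids some wall. By Lemma \ref{lmm: local}(ii), the restriction map is the homotopy colimit of the maps $E_T\to D_T$.

By Lemma \ref{lmm: intervals}(iii), $D_T\to R_T$ is an equivalence, and it is natural in $T$. So all homotopy fibers of $E_T\to D_T$ are $F\langle(-1,b)\rangle$. Let $T'\supset T$ have least element $b'$. The induced map of homotopy fibers $F\langle(-1,b')\rangle\to F\langle(-1,b)\rangle$ adds a fixed system on $C\times(b',b)$. By Lemma \ref{lmm: intervals}(iv) it is homotopic to the inclusion, which is an equivalence.

Thus all the squares of our map of diagrams are homotopy cartesian. By Puppe's theorem \cite{Pu}, the map of homotopy colimits has the same homotopy fibers as the maps $E_T\to D_T$. Since $F\langle(-1,0)\rangle\subset F\langle(-1,b)\rangle$ is an equivalence, (i) follows for $F$. The proof for $F_\R$ is identical.

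(ii) Take $T\subset(1,2)$ with least element $b$, and use the walls $C\times(\pm T)$. The same proof applies with
$$R_T=F\langle(b,2]\setminus T\rangle,\qquad E_T=F_\R\langle(-b,b)\rangle\times R_T,\qquad D_T=F\langle[1,b)\rangle\times R_T,$$
because a real system on $C\times(I\cup-I)$, for $I\subset(0,\infty)$, is the same as a system on $C\times I$.
\end{proof}

\begin{theorem}\label{thm: scanning}
If $r>N$, the scanning map $F_\R(V)\to(\Omega^{N\rho}\Th\xi)^G$ is an equivalence.
\end{theorem}

\begin{proof}
We show by induction on $\dim C$ that both scanning maps are equivalences for every coordinate subspace $C$. Lemma \ref{lmm: point} starts the induction. The sequences of Lemma \ref{lmm: fibration} map to the corresponding sequences for $F^{\rm top}$, which are fiber sequences of mapping spaces. On the base spaces and total spaces these maps are equivalences, by Lemma \ref{lmm: intervals}(ii), (iii) and the hypothesis for $C$. Hence they are equivalences on the fibers. By Lemma \ref{lmm: intervals}(i), this is the assertion for $C\times\R$.
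\end{proof}

\begin{corollary}\label{cor: concordance}
Suppose that two real systems on $V$ with parameters in $S$ give $G$-homotopic maps $S_+\wedge S^{N\rho}\to\Th\xi$. Then they are the two ends of a real system on $V$ with parameters in $S\times[0,1]$.
\end{corollary}

\begin{proof}
Compatible systems on the simplices of a finite complex glue to a system on the complex. Hence $F_\R(V)(\Delta^\bullet)$ is a Kan complex. Triangulate $S$. By Theorem \ref{thm: scanning} the two systems give homotopic simplicial maps, and a simplicial homotopy glues to the required system.
\end{proof}

\section{Spaces of polynomial systems}\label{sec: polynomial}

In this section $Y\subset\A^L$ is a smooth closed subvariety of codimension $N+c$, where $c\geq1$, and $g=(g_1,\dots,g_m)$ is a set of generators of its ideal. Let $\Phi$ be the affine space of polynomial maps $\A^N\to\A^L$ of degree at most a fixed positive integer.

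\begin{definition}\label{def: marked}
(i) Let $\widetilde\Phi$ be the set of pairs $(\phi,Z)$, where $\phi\in\Phi(\C)$ and $Z$ is a finite set of isolated points of $\phi^{-1}(Y)$. We regard $Z$ as an open subscheme of $\phi^{-1}(Y)$, with coordinate ring $\OO_Z$. For a bounded open set $U\subset\C^N$, the map $\phi\mapsto(\phi,\phi^{-1}(Y)\cap U)$ is defined on the open set where $\phi(\partial U)\cap Y=\emptyset$. These maps are the charts of a complex manifold structure on $\widetilde\Phi$, which need not be Hausdorff.

(ii) For $d\geq1$, let $\widetilde\Phi_d$ be the subset where $\dim\OO_Z\leq d$. It is open, because the length of the fibers of a finite holomorphic map is upper semicontinuous. We write $\widetilde\Phi_d(\R)$ for its fixed locus under conjugation.\qed
\end{definition}

Theorem \ref{thm: Banecki} does not apply to $\widetilde\Phi_d$, which is not a variety. We replace it as follows.

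\begin{theorem}\label{thm: model}
There are a smooth variety $H$, rational over $\R$, and a smooth morphism $H\to\Phi$ with the following properties.
\begin{enumerate}
\item[\rm(i)] The preimage of $Y$ under the evaluation $H\times\A^N\to\A^L$ has an open and closed subscheme $\mathcal Z$ which is finite over $H$. Its fibers have length at most $d$, and so define a map $\pi:H(\R)\to\widetilde\Phi_d(\R)$.
\item[\rm(ii)] The map $\pi$ is a submersion and a Serre fibration.
\item[\rm(iii)] Let $\phi:\XX\to\Phi$ be a morphism from an affine variety. Let $W\subset\XX\times\A^N$ be an open and closed subscheme of the preimage of $Y$. Suppose that the monomials of degree less than $d$ generate $\OO(W)$ as an $\OO(\XX)$-module, and that the fibers of $W\to\XX$ have length at most $d$. Then $\phi$ lifts to a morphism $\XX\to H$ under which $\mathcal Z$ pulls back to $W$.
\end{enumerate}
\end{theorem}

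\begin{proof}
Let $\mathcal P$ be the affine space of $N$-tuples $p=(p_1,\dots,p_N)$ of polynomials in $t_1,\dots,t_N$ of the form
$$p_i=t_i^d+(\mbox{terms of total degree less than }d).$$
Let $R_p$ be the quotient of the polynomial ring by $(p_1^2,\dots,p_N^2)$. Over any ring of coefficients, $R_p$ is free on the monomials with all exponents less than $2d$. Hence there is an affine scheme of tuples
$$(\phi,p,z,y,\lambda),\qquad \phi\in\Phi,\quad p\in\mathcal P,\quad z\in R_p,\quad y\in R_p^m,\quad \lambda\in\operatorname{Mat}_{N\times(m+1)}(R_p),$$
which satisfy the following equations in $R_p$:
\begin{equation}\label{eq: H}
z(1-z)=y\cdot g(\phi),\qquad \lambda s=p,\qquad\mbox{where }s=(g(\phi),z)\in R_p^{m+1}.
\end{equation}
(The first is the equation of the quadrics studied in \cite{ADF}.) Let $H$ be the open subscheme on which $\dim R_p/(s)\leq d$. Let $\mathcal Z\subset H\times\A^N$ be defined by the ideal $(g(\phi),z,p_1^2,\dots,p_N^2)$. It is finite over $H$.

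{\it Property} (i). Consider the local ring of $H\times\A^N$ at a point of $\mathcal Z$, modulo $g(\phi)$. There $1-z$ is a unit, so (\ref{eq: H}) shows first that $z$, and then that each $p_i$, lies in $(p_1^2,\dots,p_N^2)$. The $p_i$ belong to the maximal ideal. By Nakayama's lemma they vanish, and so does $z$. Thus $\mathcal Z$ is open in the zero scheme of $g(\phi)$.

{\it Smoothness.} Let $H'$ be the scheme of tuples $(\phi,p,z,y)$ which satisfy the first equation. Its linearization in $(z,y)$ is $(1-2z)\dot z-\dot y\cdot g(\phi)$. This is surjective onto $R_p$, since $(1-2z)^2\equiv1$ modulo $g(\phi)$. So $H'$ is smooth over $\Phi\times\mathcal P$.

Now fix a complex point of $H$ over $(\phi,Z)$, and linearize $\lambda s-p$ with $\phi$ held fixed. The variations of $\lambda$ give the whole kernel of $R_p^N\to\OO_Z^N$. Next take a first order deformation $p'=p+\epsilon\dot p$, where $\epsilon^2=0$. Lift it to a deformation $(\phi,p',z',y')$ in $H'$, and choose any deformation $\lambda'$ of $\lambda$. Since $p$ vanishes on $Z$, so does each $p_i'^2$, and we have a ring homomorphism $R_{p'}\to\OO_Z[\epsilon]$. It kills $g(\phi)$. It sends $z'$ to an idempotent which vanishes modulo $\epsilon$, and hence to zero. Therefore it sends $\lambda's'-p'$ to
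\begin{equation}\label{eq: linear}
-\epsilon\,\dot p|_Z .
\end{equation}
Since $\dim\OO_Z\leq d$, the polynomials of degree less than $d$ map onto $\OO_Z$. So the linearization is surjective, and $H\to\Phi$ is smooth.

{\it Rationality.} As $Y$ has codimension greater than $N$, there is a dense Zariski open set $\Phi^\circ\subset\Phi$ on which $\phi^{-1}(Y)$ is empty. Its preimage in $H$ is dense, because smooth morphisms are open. Over $\Phi^\circ$ the entries of $g(\phi)$ generate the unit ideal of $R_p$. Thus $p$ and $z$ are arbitrary, and (\ref{eq: H}) is a linear system of full rank in $(y,\lambda)$. So this preimage is a torsor under a vector bundle over an open subset of an affine space. Hence $H$ is irreducible and rational over $\R$.

{\it Property} (ii). The map $\pi$ is a submersion, because $H\to\Phi$ is smooth. We use twice the fact that a submersion whose fibers are all nonempty and contractible is a Serre fibration \cite{Me}. The assertion is local on the base, which therefore need not be Hausdorff.

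Fix $(\phi,Z)\in\widetilde\Phi_d(\R)$. The fiber $\pi^{-1}(\phi,Z)$ maps to the nonempty affine space
$$\mathcal P_Z=\{p\in\mathcal P(\R):p|_Z=0\}.$$
This map is a submersion: if $\dot p|_Z=0$, then by (\ref{eq: linear}) we can solve for the variation of $\lambda$. Let $p\in\mathcal P_Z$. Then $R_p/(g(\phi))$ is the product of $\OO_Z$ and another algebra, and $z$ ranges over the affine space of real lifts of the idempotent $(0,1)$. For each such $z$, the ideal $(s)$ is the kernel of $R_p\to\OO_Z$. So (\ref{eq: H}) is a solvable linear system in $(y,\lambda)$, of rank independent of $z$. The fiber over $p$ is thus contractible. It follows that $\pi^{-1}(\phi,Z)$ is contractible, and then that $\pi$ is a Serre fibration.

{\it Property} (iii). By hypothesis there is $p\in\mathcal P(\XX)$ which vanishes on $W$. Form $R_p$ over $\OO(\XX)$. Then $R_p/(g(\phi))$ is the product of $\OO(W)$ and another algebra. Let $z$ lift the idempotent $(0,1)$. Then $z(1-z)\in(g(\phi))$ and $p_i\in(s)$, which gives $y$ and $\lambda$.
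\end{proof}

\section{The Real cobordism of spheres and projective spaces}\label{sec: spheres}

In this section we prove that all classes on $S^n$ and $\RP^n$ are algebraic.

\begin{definition}\label{def: x}
Let $P$ be a smooth projective variety. Let $\Lambda\subset\OO_P^s$ be a subbundle on which the form $x_1^2+\cdots+x_s^2$ vanishes, and let $r$ be the rank of $E=\OO_P^s/\Lambda$. A nonzero real vector is not isotropic, so $\R^s$ injects into every fiber of $E$. This gives a $G$-map $S^s\wedge P_+\to\Th E$. We pull back the Thom class, push it forward along $P$, and denote the result by
$$x(P,\Lambda)\in\widetilde h^{\,r-\dim P}(S^s)=\MR_{s+(\dim P-r)\rho}.$$
\end{definition}

For a stably complex manifold of real dimension $2d$, let $s_d$ be the characteristic number given by the $d$-th power sum of the Chern roots. Suppose that $d=2^i-1$ with $i\geq1$. By Milnor's theorem, $s_d$ is even on $\LL_d$ and zero on decomposable elements, and $s_d(v_i)\equiv2\pmod4$. We also need a case of Rost's degree formula \cite[\S4.4]{LM}. If $P\to P_0$ is a birational morphism of smooth projective varieties of this dimension $d$, then $\frac12(s_d(P)-s_d(P_0))$ is the degree of a zero-cycle on $P_0$ defined over $\R$.

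\begin{lemma}\label{lmm: generators}
For each $s\geq0$, the classes $x(P,\Lambda)$ generate the group $\bigoplus_j\MR_{s+j\rho}$.
\end{lemma}

\begin{proof}
For $s=0$ this is Theorem \ref{thm: HK}(i). Multiplying $P$ by smooth projective varieties shows that the span of our classes is an $\LL$-module. Replacing $\Lambda\subset\OO^{s-1}$ by $\Lambda\oplus0\subset\OO^s$ multiplies $x(P,\Lambda)$ by $\pm a$. So, by induction on $s$, the span contains the kernel of $\res$. Let $J'\subset J\subset\LL$ be the images under $\res$ of the span and of the whole group. We must show that these two ideals are equal.

By Theorem \ref{thm: HK}(ii), $J=0$ unless $4$ divides $s$. So let $s$ be an odd multiple of $2^{m+2}$, where $m\geq0$. A monomial in the $v_{i,l}$ with degree in $s+\Z\rho$ has a factor with $i\leq m$. Hence
\begin{equation}\label{eq: J}
J\otimes\Z_{(2)}\subset(2,v_1,\dots,v_m).
\end{equation}

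If $\Lambda$ has rank $s/2$, the map $P\times\R^s\to E$ is an isomorphism of real vector bundles. Then $\res x(P,\Lambda)$ is the class of the manifold $P(\C)$ with the stable complex structure $TP-E$ given by this trivialization. First take $P=\operatorname{Spec}\C$. Its two complex points give conjugate complex structures on $\R^s$, which define the same orientation because $s/2$ is even. Thus $2\in J'$.

Next let $1\leq i\leq m$ and $d=2^i-1$, and let $P_0\subset\PP^{d+1}$ be the quadric defined by the sum of the squares of the coordinates. Over its function field, the sum of $2^{i+1}$ squares is an isotropic Pfister form, and is therefore hyperbolic \cite[Chapter X]{La}. A maximal isotropic subspace defines a rational map from $P_0$ to a Grassmannian. Resolving its indeterminacy, we get a birational morphism $P\to P_0$ from a smooth projective variety, and an isotropic subbundle $\Lambda_0\subset\OO_P^{2^{i+1}}$ of rank $2^i$. Let $\Lambda$ be the sum of $s/2^{i+1}$ copies of $\Lambda_0$, and put $w_i=\res x(P,\Lambda)\in J'$.

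Neither $P_0$ nor $P$ has a real point, so all zero-cycles on them have even degree. Since $s_d(P_0)=2(d+2-2^d)$, the degree formula gives $s_d(P)\equiv2\pmod4$. The bundle $E$ is a sum of an even number of copies of one algebraic bundle, so its contribution to $s_d$ is divisible by $4$. Hence $s_d(w_i)\equiv2\pmod4$.

By (\ref{eq: J}) we can write $w_i=b_0v_0+\cdots+b_iv_i$, with $b_i\in\Z_{(2)}$. Applying $s_d$, we see that $b_i$ is a unit. So $2,w_1,\dots,w_m$ generate the right hand side of (\ref{eq: J}), and $J/J'$ vanishes after localization at $2$. It is also killed by $2$, because $2\in J'$. Thus $J'=J$.
\end{proof}

\begin{theorem}\label{thm: spheres}
For $n\geq1$ and all $j$, every class in $h^j(S^n)$ and in $h^j(\RP^n)$ is algebraic.
\end{theorem}

\begin{proof}
Let $\overline Q_n\subset\PP^{n+1}$ be the quadric $x_0^2+\cdots+x_n^2=w^2$. Let $A_n\subset\PP^n$ be its section by the hyperplane $w=0$, and put $Q_n=\overline Q_n\setminus A_n$. The $G$-space $Q_n$ deformation retracts onto $S^n$, compatibly with $x\mapsto-x$. Hence $\PP^n\setminus A_n=Q_n/\{\pm1\}$ deformation retracts onto $\RP^n$.

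Let $(P,\Lambda)$ be as in Definition \ref{def: x}, with $s=n$. Map $W=\PP(\OO\oplus\Lambda)$ to $\overline Q_n$ by sending $[w:\lambda]$ to the point with coordinates $w$, $x_0=w$ and $(x_1,\dots,x_n)=\lambda$. The section $(x_1,\dots,x_n)\bmod\Lambda$ of $E$ on $Q_n\times P$ is transversal to zero, and the part of its zero locus with $x_0=1$ is the part of $W$ over $Q_n$. This part meets $S^n\times P$ in $\{(1,0,\dots,0)\}\times P$, and $x_1,\dots,x_n$ are local coordinates on $S^n$ at that point. So $[W]=\pm x(P,\Lambda)$. By Lemma \ref{lmm: generators}, these classes and $\LL$ generate $h^*(S^n)$. This proves the assertion for $S^n$. It also shows that $h^*(\overline Q_n)\to h^*(Q_n)$ is surjective.

Write $h^{\rm odd}(T)=\bigoplus_j\MR^{j\rho+1}(T)$. This vanishes for a point, by Theorem \ref{thm: HK}(i). We show by induction that $h^{\rm odd}(A_n)=0$, starting from $A_0=\emptyset$. The complement of a real point in $\overline Q_n$ contains, as a smooth closed divisor, the total space of a line bundle over $A_{n-1}$. The complement of this divisor is $\A^n$. So the Gysin sequences and the inductive hypothesis give $h^{\rm odd}(\overline Q_n)=0$. The exact sequence
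$$h^*(\overline Q_n)\to h^*(Q_n)\to h^{\rm odd}(A_n)\to h^{\rm odd}(\overline Q_n)$$
now shows that $h^{\rm odd}(A_n)=0$.

By the Gysin sequence of $A_n\subset\PP^n$, the restriction $h^*(\PP^n)\to h^*(\RP^n)$ is therefore surjective. Since the linear subspaces generate $h^*(\PP^n)$ over $\LL$, the assertion for $\RP^n$ follows.
\end{proof}

\section{Proof of the main results}\label{sec: proofs}

\begin{proof}[Proof of Theorem \ref{thm: I}]
Suppose that $M$ is isotopic to a nonsingular algebraic subset $M'\subset X$. The Zariski closure of $M'$ in a complexification meets $X$ exactly in $M'$, and is smooth there. Let $W$ be a resolution which does not change the smooth locus. Then $[M]=[M']=[W]$ is algebraic.

Conversely, suppose that $[M]$ is algebraic. By Theorem \ref{thm: finite}, $[M]=[W]$, where $W$ is smooth and finite over an affine complexification $\XX$.

\medskip
{\it Step 1. We join $W$ to $M$ by a family of systems.}
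Let $B_{r,k}$ be the smooth affine variety of idempotent $k\times k$ matrices of rank $r$, and let $\gamma_{r,k}$ be the bundle of their images. The $G$-space $B_{r,k}$ deformation retracts onto the complex Grassmannian, so
\begin{equation}\label{eq: colim}
h^c(X)=\operatorname*{colim}_{N,k}\,[X_+\wedge S^{N\rho},\Th\gamma_{N+c,k}]^G.
\end{equation}
Suspension corresponds to the {\it stabilization} $(Z,\phi)\mapsto(Z\times\{0\},\phi\times\mathrm{id}_\C)$, which adds one variable and one equation to a system.

Embed $W$ in $\XX\times\A^N$ over $\XX$. Its normal bundle is a summand of a trivial bundle, and so has an algebraic bundle map to some $\gamma_{N+c,k}$. Since the varieties are affine, their normal sequences split algebraically over $\R$. These splittings give an equivariant holomorphic tubular neighborhood of $W$, whose $1$-jet along $W$ is algebraic. Composing it with the bundle map and restricting to $X\times\C^N$, we get a real system $u_W$ with parameters in $X$. Its scanning map is the Pontryagin--Thom map of $[W]$.

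In the same way, a tubular neighborhood of $M$ and a smooth bundle map from its normal bundle to the real part of some $\gamma_{c,k}$ give a real system $u_M$ with $N=0$. It represents $[M]$.

By (\ref{eq: colim}), after stabilization the two systems take values in the same bundle $\gamma\to B$ and have $G$-homotopic scanning maps. By Corollary \ref{cor: concordance}, they are the ends of a real system with parameters in $K=X\times[0,1]$.

\medskip
{\it Step 2. We replace the target by an affine space.}
Choose an algebraic vector bundle $E$ on $B$ such that $TB\oplus\gamma\oplus E$ is trivial. Embed its total space $Y$ as a closed subvariety of some $\A^L$. The normal bundle of $Y$, restricted to $B$, is stably isomorphic to $\gamma$. After increasing $L$, it is isomorphic to $\gamma\oplus\OO^j$ for some $j$. Split the normal sequence, and define
$$\iota:\gamma\oplus\OO^j\to\A^L,\qquad \iota(b,v)=b+v.$$
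Near the zero section, $\iota$ is transversal to $Y$ and $\iota^{-1}(Y)=B$. Stabilize our system $j$ more times, write $N$ again for the number of variables, and compose with $\iota$. Now $Y$ has codimension $N+c$. We obtain a compact set $Z\subset K\times\C^N$ with finite fibers over $K$, and an equivariant germ $\psi$ along $Z$ of a continuous, fiberwise holomorphic map to $\C^L$, with $\psi^{-1}(Y)=Z$.

At the end belonging to $M$, the germ $\psi$ is affine linear in $t\in\C^N$. Its coefficients are smooth real functions near $M$, and we extend them smoothly over $X$.

At the end belonging to $W$, the germ $\psi$ comes from a holomorphic germ along $W$ with algebraic $1$-jet. Since $\XX\times\A^N$ is affine, there is a morphism $\psi_W:\XX\times\A^N\to\A^L$ with the same $1$-jet along $W$. It is transversal to $Y$ along $W$, so $W$ is an open and closed subscheme of $\psi_W^{-1}(Y)$. The linear homotopy from $\psi$ to $\psi_W$ has constant $1$-jet along $W$, and so does not change the preimage of $Y$ near $W$. We append this homotopy to our family. After reparametrizing $[0,1]$, we may assume that near both ends $\psi$ is independent of the parameter in $[0,1]$ and polynomial in $t$.

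\medskip
{\it Step 3. We make the whole family polynomial.}
Each point of $K$ has a compact neighborhood $K'$ with the following property. There is an invariant, polynomially convex, finite union $D$ of small disjoint closed polydiscs such that $\psi$ is defined near $K'\times D$, and the part of $Z$ over $K'$ lies in $K'\times\operatorname{int}D$. By the Oka--Weil theorem, $\psi$ is a uniform limit on $K'\times D$ of polynomials in $t$ with continuous coefficients. Averaging under conjugation makes the coefficients real.

Glue these approximations by a finite partition of unity on $K$, using the given polynomials near the two ends. We obtain polynomial families $\psi'$ which are unchanged at the ends, and which are as close to $\psi$ as we wish on a fixed invariant compact neighborhood $O$ of $Z$ with $\psi^{-1}(Y)\cap O=Z$. If $\psi'$ is close enough, the set $Z'=\psi'^{-1}(Y)\cap O$ lies in the interior of $O$. Its fibers over $K$ are then compact analytic sets, and hence finite. So $(\psi',Z')$ defines a continuous map
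$$u:X\times[0,1]\to\widetilde\Phi_d(\R),$$
provided that the degree bound defining $\Phi$, and then $d$, are large enough. Let $u_0$ be its end belonging to $W$, and $u_1$ its end belonging to $M$.

\medskip
{\it Step 4. We approximate.}
For $d$ large, Theorem \ref{thm: model}(iii) applies to $(\psi_W,W)$ and lifts $u_0$ to a regular map $X\to H(\R)$. By Theorem \ref{thm: model}(ii), the homotopy $u$ lifts as well. Thus $u_1$ has a lift $f:X\to H(\R)$ which is homotopic to a regular map. As $u_1$ is smooth and $\pi$ is a submersion, we may take the lift $f$ to be smooth.

The evaluation $H\times\A^N\to\A^L$ is smooth, so $\mathcal Z$ is smooth of dimension $\dim H-c$. Let $H_1\subset H$ be the Zariski open set over which the fibers of $\mathcal Z$ have length at most $1$. Over $H_1$, the finite morphism $\mathcal Z\to H$ is a closed immersion. Its image is a smooth closed subvariety $\Sigma\subset H_1$ of codimension $c$, the resultant locus.

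By construction, the marked scheme of $u_1(x)$ is the reduced point $0$ if $x\in M$, and is empty otherwise. Hence $f(X)\subset H_1(\R)$ and $f^{-1}(\Sigma)=M$. Moreover, the map $X\times\R^N\to\R^L$ given by $u_1$ is transversal to $Y(\R)$ along $M\times\{0\}$. This says that $f\times\mathrm{id}$ is transversal to $\mathcal Z(\R)$, that is, that $f$ is transversal to $\Sigma(\R)$.

By Theorem \ref{thm: Banecki}, there are regular maps $f':X\to H(\R)$ arbitrarily close to $f$ in the $C^\infty$ topology. Since $X$ is compact, a sufficiently close $f'$ takes values in $H_1(\R)$ and is transversal to $\Sigma(\R)$. Then $f'^{-1}(\Sigma)$ is a nonsingular algebraic subset of $X$. By the implicit function theorem, it is the image of an embedding of $M$ which tends to the inclusion as $f'$ tends to $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: II}]
For $S^n$ and $\RP^n$, combine Theorem \ref{thm: I} with Theorem \ref{thm: spheres}. Stereographic projection identifies $\R^n$ biregularly with the complement of a point in $S^n$. A sufficiently close algebraic approximation in $S^n$ of a compact submanifold of $\R^n$ misses this point, and is therefore a nonsingular algebraic subset of $\R^n$.
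\end{proof}

\begin{thebibliography}{99}

\bibitem{AK1} S. Akbulut and H. King, On approximating submanifolds by algebraic sets and a solution to the Nash conjecture, Invent. Math. {\bf 107} (1992).

\bibitem{AK2} S. Akbulut and H. King, Transcendental submanifolds of $\R^n$, Comment. Math. Helv. {\bf 68} (1993).

\bibitem{Ar} S. Araki, Orientations in $\tau$-cohomology theories, Japan. J. Math. {\bf 5} (1979).

\bibitem{ADF} A. Asok, B. Doran and J. Fasel, Smooth models of motivic spheres and the clutching construction, Int. Math. Res. Not. (2017).

\bibitem{B1} J. Banecki, Relative Stone--Weierstrass theorem for mappings between varieties, arXiv:2408.09233.

\bibitem{B2} J. Banecki, Retract rational varieties are uniformly retract rational, arXiv:2411.17892.

\bibitem{B3} J. Banecki, Invariants of real affine varieties based on their complexifications, arXiv:2605.22941.

\bibitem{Be} O. Benoist, On the subvarieties with nonsingular real loci of a real algebraic variety, Geom. Topol. {\bf 28} (2024).

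\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, Real Algebraic Geometry, Springer, 1998.

\bibitem{BK} J. Bochnak and W. Kucharz, On approximation of maps into real algebraic homogeneous spaces, J. Math. Pures Appl. {\bf 161} (2022).

\bibitem{EHKSY} E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo and M. Yakerson, Modules over algebraic cobordism, Forum Math. Pi {\bf 8} (2020).

\bibitem{GRW} S. Galatius and O. Randal-Williams, Monoids of moduli spaces of manifolds, Geom. Topol. {\bf 14} (2010).

\bibitem{GM} J. Greenlees and L. Meier, Gorenstein duality for real spectra, Algebr. Geom. Topol. {\bf 17} (2017).

\bibitem{HK} P. Hu and I. Kriz, Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence, Topology {\bf 40} (2001).

\bibitem{Hu} C. Huang, Smoothing low-dimensional cycles in algebraic cobordism, arXiv:2605.04347.

\bibitem{Ki} H. King, Approximating submanifolds of real projective space by varieties, Topology {\bf 15} (1976).

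\bibitem{KV} J. Koll\'ar and C. Voisin, Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension, Ann. of Math. {\bf 200} (2024).

\bibitem{KY} A. Kozlowski and K. Yamaguchi, The homotopy type of spaces of real resultants with bounded multiplicity, arXiv preprint, March 2018.

\bibitem{La} T. Y. Lam, Introduction to Quadratic Forms over Fields, Amer. Math. Soc., 2005.

\bibitem{LM} M. Levine and F. Morel, Algebraic Cobordism, Springer, 2007.

\bibitem{Me} G. Meigniez, Submersions, fibrations and bundles, Trans. Amer. Math. Soc. {\bf 354} (2002).

\bibitem{Na} J. Nash, Real algebraic manifolds, Ann. of Math. {\bf 56} (1952).

\bibitem{Pu} V. Puppe, A remark on ``homotopy fibrations'', Manuscripta Math. {\bf 12} (1974).

\bibitem{Qu} D. Quillen, On the formal group laws of unoriented and complex cobordism theory, Bull. Amer. Math. Soc. {\bf 75} (1969).

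\bibitem{Se} G. Segal, The topology of spaces of rational functions, Acta Math. {\bf 143} (1979).

\bibitem{To} A. Tognoli, Su una congettura di Nash, Ann. Scuola Norm. Sup. Pisa {\bf 27} (1973).

\end{thebibliography}

\end{document}
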